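\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\title{Nearly regular induced subgraphs of almost linear order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(n,c)$ be the largest number $k$ such that every graph on $n$ vertices has an induced subgraph on at least $k$ vertices whose maximum degree is at most $c$ times its minimum degree. Alon, Krivelevich and Sudakov proved that $n^{1-O(1/c)}\le f(n,c)\le O(cn/\log n)$ for fixed $c>2.1$, which leaves a polynomial gap. We close this gap up to a power of the logarithm: $f(n,c)=n/(\log n)^{\Theta(1)}$ for every fixed $c>2$. For $c$ close to $1$, their lower bound has an exponent that vanishes as $c\to1$. We show that $f(n,1+n^{-\gamma})\ge n^{\gamma}$ for an absolute constant $\gamma>0$ and all large $n$. We also show that every bipartite graph contains an $\eps$-degree-regular pair whose relative size is polynomial in $\eps$. All three results come from a reweighting theorem for symmetric nonnegative matrices, which is proved by a minimax argument and a second-order step.
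\end{abstract}

\section{Introduction}

Many arguments in extremal graph theory begin by passing to a subgraph in which all degrees are comparable. If edges may be deleted, classical tools are available for this purpose. The task is harder when the subgraph has to be \emph{induced}, because the only way to correct one degree is to delete vertices, and each deletion disturbs other degrees. Erd\H{o}s, Fajtlowicz and Staton asked how large a regular induced subgraph every graph must contain \cite{erdos}.

Here we study the approximate version of their question, introduced by Alon, Krivelevich and Sudakov \cite{aks}. Write $\Delta(H)$, $\delta(H)$ and $d(H)$ for the maximum, minimum and average degree of a graph $H$. For $c\ge1$, call $H$ \emph{$c$-nearly regular} if $\Delta(H)\le c\,\delta(H)$. In particular, a graph without edges is $c$-nearly regular. Let $f(n,c)$ be the largest $k$ such that every graph on $n$ vertices has a $c$-nearly regular induced subgraph on at least $k$ vertices. It is shown in \cite{aks} that
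\begin{equation}\label{eq:aks1}
 n^{1-O(1/c)}\le f(n,c)\le O(cn/\log n)\qquad\text{for fixed } c>2.1,
\end{equation}
and that
\begin{equation}\label{eq:aks2}
 f(n,1+\eps)\ge n^{\Omega(\eps^2/\log(1/\eps))}\qquad\text{for fixed small }\eps>0.
\end{equation}
To our knowledge, these are the best previous lower bounds. They do not determine the exponent of $n$ for any fixed $c$. They also leave open whether the exponent in \eqref{eq:aks2} must tend to zero with $\eps$.

Deleting vertices of large degree is cheap, but it can lower the average degree as much as the maximum degree. The deletion may then have to be repeated about $\log n$ times, which causes the polynomial loss in \eqref{eq:aks1}. Density increment arguments avoid this, but their cost is exponential in a power of $1/\eps$.

We take a different route. We give the vertices weights, to be used later as sampling probabilities, and measure how far the weighted degrees are from $1$ on average over the weights themselves. Since the adjacency matrix is symmetric, a certificate that this quantity cannot be reduced to first order is itself a direction in which the weights can be moved. Along that direction the quantity is reduced to second order. Thus there is always a way to make progress, and each step costs only a constant factor in the number of vertices.

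\subsection{Our contribution}

We prove the following.
\begin{itemize}
\item Theorem \ref{thm:reweight} shows that, for any symmetric nonnegative matrix, the weighted degrees can be made equal up to an average error $\eta$ at a cost polynomial in $1/\eta$. The exponent does not depend on the size, density or rank of the matrix.
\item Theorem \ref{thm:main} gives $f(n,2+\eps)\ge n(\eps/\ln n)^{C}$ with an absolute constant $C$. With the upper bound in \eqref{eq:aks1}, this determines $f(n,c)$ up to a power of $\log n$ for every fixed $c>2$. The same lower bound holds for induced subgraphs whose average degree is at least $1-\eps$ times their maximum degree.
\item Theorem \ref{thm:additive} gives, in every graph, an induced subgraph on $k\ge\eps^Cn$ vertices whose degrees differ by at most $\eps k$. It also gives the analogous statement for pairs of vertex sets.
\item Corollary \ref{cor:poly} gives $f(n,1+n^{-\gamma})\ge n^\gamma$ for large $n$. This replaces the exponent in \eqref{eq:aks2} by an absolute constant and lets $\eps$ be polynomially small.
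\end{itemize}
We do not determine the exponent of $f(n,c)$ for $1<c\le2$, and we make no claim about exactly regular subgraphs. No attempt has been made to optimize the constants.

\subsection{Literature overview}

For exactly regular induced subgraphs, Ramsey's theorem gives $f(n,1)=\Omega(\log n)$. Erd\H{o}s, Fajtlowicz and Staton conjectured that $f(n,1)/\log n\to\infty$ \cite{erdos}, and the bound $f(n,1)=O(n^{1/2}\log^{3/4}n)$ is proved in \cite{aks}. The closest work to ours is \cite{aks}. Two standard deletion arguments that are used there appear here too: removing vertices of large degree at the start (Lemma \ref{lem:start}), and removing vertices of small degree at the end. Our new step lies between them.

For subgraphs that need not be induced, regularization goes back to Erd\H{o}s and Simonovits \cite{es}. See also the solution of the Erd\H{o}s--Sauer problem by Janzer and Sudakov \cite{js}. These methods delete edges and do not apply in our setting.

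In dense graphs, nearly equal degrees follow from quasirandomness. However, the guaranteed relative size of an $\eps$-regular pair in Szemer\'edi's sense is exponentially small in a power of $1/\eps$; see \cite{prr,cf}. Garbe and Hladk\'y \cite{gh} considered the weaker notion of an \emph{$\eps$-degular} pair, in which only the degrees are controlled. They showed that partitions into such pairs still require a tower-type number of parts. Theorem \ref{thm:additive} shows that a single degular pair can be found at polynomial cost.

The use of vertex weights and a quadratic form to select a subgraph is familiar from Motzkin and Straus \cite{ms}. Moving a fractional solution along a kernel vector is a standard device in discrepancy theory \cite{bf}, and choosing the better of two opposite directions is the idea of pipage rounding \cite{as}. Our second-order step has the same flavour, but we use no results from these papers.

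Section \ref{sec:weights} introduces the degree defect and proves the reweighting theorem. Section \ref{sec:graphs} states and proves the results on graphs. Section \ref{sec:algorithm} describes the resulting procedure and illustrates its second-order step, and Section \ref{sec:conclusions} discusses the remaining questions.

\section{Vertex weights and the degree defect}\label{sec:weights}

In this section, $V$ is a finite set and $M\in\R^{V\times V}$ is a symmetric matrix with nonnegative entries. The diagonal need not vanish.

\subsection{The reweighting theorem}

A \emph{weight} is a function $a:V\to[0,\infty)$ that is not identically zero. We write $|a|=\sum_xa(x)$ and $\E_a h=|a|^{-1}\sum_x a(x)h(x)$. We call $(Ma)(x)$ the \emph{weighted degree} of $x$. Let
\[
 F(t)=\max\{-t,2t\}=\max_{z\in[-1,2]}zt .
\]
The function $F$ is convex, positively homogeneous and $2$-Lipschitz, and $F(t)\ge|t|$.

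\begin{definition}
The \emph{size} and the \emph{degree defect} of a weight $a$ are
\[
 N(a)=\frac{|a|}{\max_xa(x)}\qquad\text{and}\qquad \sigma(a)=\E_aF(Ma-1).
\]
\end{definition}

Thus $N(a)$ is the expected number of vertices kept when each $x$ is kept with probability $a(x)/\max a$. Vertices of weight zero do not contribute to the defect, so their degrees are unconstrained.

\begin{theorem}[Reweighting]\label{thm:reweight}
Let $C_0=2\cdot10^6$, $K\ge1$ and $0<\eta\le1/2$. If a weight $a$ satisfies $\sigma(a)\le1-1/K$, then there is a weight $b$ with
\[
 \sigma(b)\le\eta\qquad\text{and}\qquad N(b)\ge(\eta/K)^{C_0}N(a).
\]
\end{theorem}

The theorem follows by iterating the next lemma.

\begin{lemma}[Descent]\label{lem:descent}
Let $a$ be a weight with $0<\sigma(a)<1$. Then there is a weight $b$ with $N(b)\ge N(a)/3$ and
\[
 \sigma(b)\le\sigma(a)-10^{-6}\sigma(a)\bigl(1-\sigma(a)\bigr).
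\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:reweight}]
Put $\kappa=10^{-6}$ and $\rho=\sigma/(1-\sigma)$. One application of Lemma \ref{lem:descent} multiplies $\rho$ by at most
\[
 \frac{1-\kappa(1-\sigma)}{1+\kappa\sigma}\le\frac1{1+\kappa}.
\]
Initially $\rho\le K$, and always $\sigma\le\rho$. Hence $\sigma\le\eta$ after $m\le1+\ln(K/\eta)/\ln(1+\kappa)$ applications. Since $\ln3/\ln(1+\kappa)<1.1\cdot10^6$ and $\eta/K\le1/2$, we have $3^{-m}\ge(\eta/K)^{C_0}$.
\end{proof}

\subsection{Proof of the descent lemma}

Throughout the proof we abbreviate $\E=\E_a$, $\sigma=\sigma(a)$ and $\tau=1-\sigma$. For $u:V\to\R$, define $Tu=M(au)$, where the product $au$ is taken pointwise. Since $M$ is symmetric and nonnegative,
\begin{equation}\label{eq:sym}
 \E[v\,Tu]=\E[u\,Tv]\qquad\text{and}\qquad|Tu|\le T|u|.
\end{equation}
Set $g=T\one=Ma$ and $t=g-1$, so that $\sigma=\E F(t)$. We first dispose of a case in which the weighted degrees are badly scaled.

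\begin{lemma}\label{lem:scale}
If $\E g>24\tau$, then there is a weight $b$ with $N(b)\ge N(a)/3$ and $\sigma(b)\le\sigma-\tau$.
\end{lemma}

\begin{proof}
Let $\varphi(y)=1-F(y-1)=\min\{y,3-2y\}$. Then $1-\sigma(b)=\E_b\varphi(Mb)$ for every weight $b$, and it suffices to make this quantity at least $2\tau$. Put
\[
 S=\{g>6\},\qquad p=\E\one_S,\qquad m=\E[g\one_S],\qquad g'=T\one_{S^c}=g-T\one_S.
\]
Since $F(t)\ge10$ on $S$, we have $p<1/10$. Hence every positive multiple of $a\one_{S^c}$ has size at least $N(a)/3$. By \eqref{eq:sym}, $\E[T\one_S]=m$.

Suppose that $m\le\E g/4$, and take $b=a\one_{S^c}/6$. On $S^c$ we have $Mb=g'/6\le1$, so $\varphi(Mb)=g'/6$ there. Therefore
\[
 1-\sigma(b)=\frac{\E[g'\one_{S^c}]}{6(1-p)}\ge\frac{\E g-2m}{6}\ge\frac{\E g}{12}>2\tau .
\]

Suppose instead that $m>\E g/4$, and take $b=a\one_{S^c}$. The slope of $\varphi$ is at most $1$, so $\varphi(g')\ge\varphi(g)-T\one_S$. Using $p\le m/6$, we get
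\[
 \E[\varphi(g')\one_{S^c}]\ge\tau-\E[(3-2g)\one_S]-m=\tau+m-3p\ge\tau+\frac m2>2\tau .
\]
Division by $1-p$ only increases this positive quantity, so $1-\sigma(b)>2\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:descent}]
By Lemma \ref{lem:scale}, we may assume that $\E g\le24\tau$. We look for a weight of the form $b=a(1+v)$ with $|v|\le1/2$. Every such weight has $N(b)\ge N(a)/3$ and $Mb-1=t+Tv$. Consequently,
\[
 \sigma(b)-\sigma=\frac{J(v)}{\E[1+v]},\qquad\text{where}\qquad J(v)=\E\bigl[(1+v)\bigl(F(t+Tv)-\sigma\bigr)\bigr].
\]
As $\E[1+v]\le3/2$, it is enough to find $v$ with $|v|\le1/2$ and
\begin{equation}\label{eq:goal}
 J(v)\le-\frac{\sigma\tau}{221184}.
\end{equation}

For $u\in[-1,1]^V$ and $z\in[-1,2]^V$, define
\[
 L(u,z)=\sigma-\E[z(t+Tu)]-\E\bigl[u\bigl(F(t)-\sigma\bigr)\bigr].
\]
This function is affine in each variable, and both variables range over compact convex sets. Von Neumann's minimax theorem therefore gives $\max_u\min_zL=\min_z\max_uL$. Call the common value $\Gamma$. Carrying out the inner optimizations, with \eqref{eq:sym} in the second one, we obtain
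\begin{align}
 \Gamma&=\max_{u\in[-1,1]^V}\Bigl\{\sigma-\E F(t+Tu)-\E\bigl[u\bigl(F(t)-\sigma\bigr)\bigr]\Bigr\}\label{eq:primal}\\
 &=\min_{z\in[-1,2]^V}\Bigl\{\E\bigl[F(t)-zt\bigr]+\E\bigl|Tz+F(t)-\sigma\bigr|\Bigr\}.\label{eq:dual}
\end{align}

\emph{Case 1: $\Gamma\ge\sigma\tau/24$.} Let $u$ attain the maximum in \eqref{eq:primal}, and put $B=\E|Tu|$. We bound $B$ in two ways. Since $\Gamma\ge0$,
\[
 \E F(t+Tu)\le\sigma+\E|F(t)-\sigma|\le3\sigma,
\]
and hence $B\le\E|t+Tu|+\E|t|\le4\sigma$. Also $B\le\E[T|u|]\le\E g\le24\tau$. One of $\sigma$ and $\tau$ is at least $1/2$, so $B\le48\sigma\tau$.

For $0<s\le1/2$, the convexity and the Lipschitz bound of $F$ give
\begin{align*}
 J(su)&=\E F(t+sTu)-\sigma+s\,\E\bigl[u\bigl(F(t+sTu)-\sigma\bigr)\bigr]\\
 &\le s\bigl(\E F(t+Tu)-\sigma\bigr)+s\,\E\bigl[u\bigl(F(t)-\sigma\bigr)\bigr]+2s^2B\\
 &=-s\Gamma+2s^2B\le\sigma\tau\Bigl(-\frac s{24}+96s^2\Bigr).
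\end{align*}
The choice $s=1/4608$ yields \eqref{eq:goal}.

\emph{Case 2: $\Gamma<\sigma\tau/24$.} Let $z$ attain the minimum in \eqref{eq:dual}, and set
\[
 e=F(t)-zt\ge0,\qquad r=Tz+F(t)-\sigma .
\]
Then $\E e+\E|r|=\Gamma$. Let $\zeta=2$ where $t>0$ and $\zeta=-1$ where $t\le0$, so that $F(t)=\zeta t$ and $e=(\zeta-z)t$. We move in the direction $u=z-\sigma$, which satisfies $|u|\le2$. Since $T\one=1+t$,
\begin{equation}\label{eq:key}
 Tu=Tz-\sigma(1+t)=r-(\zeta+\sigma)\,t .
\end{equation}
Thus, up to the small error $r$, this direction multiplies the deviation of each degree by a factor.

Let $s=\pm1/4$. Then $|su|\le1/2$ and $1-s(\zeta+\sigma)>0$. By \eqref{eq:key}, and because $F$ is positively homogeneous and $2$-Lipschitz,
\[
 F(t+sTu)\le\bigl(1-s(\zeta+\sigma)\bigr)F(t)+\tfrac12|r| .
\]
As $0\le1+su\le3/2$, it follows that
\[
 J(su)\le\E\Bigl[(1+su)\Bigl(\bigl(1-s(\zeta+\sigma)\bigr)F(t)-\sigma\Bigr)\Bigr]+\tfrac34\E|r| .
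\]
We average this inequality over the two signs of $s$. The terms that are linear in $s$ cancel, and the constant term is $\E F(t)-\sigma=0$. Hence
\begin{equation}\label{eq:avg}
 \frac{J(u/4)+J(-u/4)}2\le-\frac1{16}\E\bigl[u(\zeta+\sigma)F(t)\bigr]+\frac34\E|r| .
\end{equation}
Now $u=(\zeta-\sigma)-(\zeta-z)$ and $(\zeta-z)F(t)=\zeta e$. Since $\zeta^2\ge1$ and $\zeta(\zeta+\sigma)\le6$,
\[
 u(\zeta+\sigma)F(t)=(\zeta^2-\sigma^2)F(t)-\zeta(\zeta+\sigma)e\ge\tau F(t)-6e .
\]
The right-hand side of \eqref{eq:avg} is therefore at most
\[
 -\frac{\sigma\tau}{16}+\frac38\E e+\frac34\E|r|\le-\frac{\sigma\tau}{16}+\frac34\Gamma\le-\frac{\sigma\tau}{32}.
\]
So one of $v=u/4$ and $v=-u/4$ satisfies \eqref{eq:goal}.
\end{proof}

\section{Nearly regular induced subgraphs}\label{sec:graphs}

We now turn to graphs. The constant $C$ in the following statements is absolute. We write $|H|$ for the number of vertices of $H$, and $\deg(x,U)$ for the number of neighbours of $x$ in a set $U$.

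\medskip\noindent\textbf{Relative error.} Our main result applies to graphs of any density.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $0<\eps\le1$.
\begin{itemize}
\item[(i)] Every graph on $n$ vertices has an induced subgraph $H$ with $|H|\ge n(\eps/\ln n)^C$ and $d(H)\ge(1-\eps)\Delta(H)$.
\item[(ii)] We have $f(n,2+\eps)\ge n(\eps/\ln n)^C$.
\end{itemize}
\end{theorem}

The proof is given in Section \ref{subsec:relative}. By \eqref{eq:aks1}, a logarithmic factor cannot be avoided in (ii).

\medskip\noindent\textbf{Additive error.} If degrees are compared with the order of the subgraph, no logarithm is needed, and all degrees can be controlled from both sides.

\begin{theorem}\label{thm:additive}
Let $0<\eps\le1/2$.
\begin{itemize}
\item[(i)] Every graph on $n$ vertices has an induced subgraph $H$ with $|H|\ge\eps^Cn$ and $\Delta(H)-\delta(H)\le\eps|H|$.
\item[(ii)] Every bipartite graph with parts $X,Y$ of size $n$ has sets $X'\subseteq X$ and $Y'\subseteq Y$, each of size at least $\eps^Cn$, such that
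\[
 |\deg(x,Y')-\deg(x',Y')|\le\eps|Y'|\quad\text{and}\quad|\deg(y,X')-\deg(y',X')|\le\eps|X'|
\]
for all $x,x'\in X'$ and $y,y'\in Y'$.
\end{itemize}
\end{theorem}

In particular, the pair in (ii) is $\eps$-degular in the sense of \cite{gh}, with no exceptional vertices. Because the dependence on $\eps$ is polynomial, we may take $\eps$ to be a negative power of $n$.

\begin{corollary}\label{cor:poly}
There is an absolute constant $\gamma>0$ such that $f(n,1+n^{-\gamma})\ge n^\gamma$ for all sufficiently large $n$.
\end{corollary}

Theorem \ref{thm:additive} and Corollary \ref{cor:poly} are proved in Section \ref{subsec:additive}.

\subsection{Basic properties}

The first lemma supplies a weight to start from. It is the usual repeated deletion of vertices of large degree, as in \cite{aks}, with a logarithmic threshold.

\begin{lemma}\label{lem:start}
Let $n\ge3$ and $\ell=\lceil\log_2n\rceil$. Every graph on $n$ vertices has an independent set of size at least $n/4$, or an induced subgraph $H$ with $|H|\ge n/2$ and $0<\Delta(H)\le4\ell\,d(H)$.
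\end{lemma}

\begin{proof}
Let $H_0$ be the given graph. If $d(H_i)\ge1$, obtain $H_{i+1}$ by deleting all vertices of degree greater than $2\ell\,d(H_i)$. This removes at most a $1/(2\ell)$ fraction of the vertices. If $d(H_{i+1})\ge d(H_i)/2$, we stop, and then $0<\Delta(H_{i+1})\le4\ell\,d(H_{i+1})$. Otherwise the average degree has been halved, and we continue.

Since $d(H_0)<2^\ell$, there are at most $\ell$ rounds, so at least $n/2$ vertices remain throughout. If we reach $d(H_i)<1$, deleting one endpoint of each edge leaves an independent set of size at least $|H_i|/2\ge n/4$.
\end{proof}

The second lemma converts weights into vertex sets.

\begin{lemma}\label{lem:sample}
Let $M$ have entries in $[0,2]$, and let $b$ be a weight with $Mb\le2$ on $\supp b$. Put $D=1/\max b$, and let $U$ contain each $x\in V$ independently with probability $Db(x)$. For $0<\theta\le1$, with probability at least $1-2|V|e^{-\theta^2D/10}$,
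\begin{equation}\label{eq:conc}
 \bigl|(M\one_U)(x)-D\,(Mb)(x)\bigr|\le\theta D\qquad\text{for all }x\in\supp b .
\end{equation}
\end{lemma}

\begin{proof}
For $x\in\supp b$, the quantity $(M\one_U)(x)$ is a sum of independent variables with values in $[0,2]$. Its mean is $D(Mb)(x)\le2D$, and its variance is at most $4D$. By Bernstein's inequality, a deviation of more than $\theta D$ has probability at most
\[
 2\exp\Bigl(-\frac{\theta^2D^2}{8D+4\theta D/3}\Bigr)\le2e^{-\theta^2D/10}.
\]
A union bound finishes the proof.
\end{proof}

\subsection{Proofs for relative error}\label{subsec:relative}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Claim (i):} Since $\eps/\ln n\le1/\ln3<1$, constant factors can be absorbed by increasing $C$. Independent sets satisfy the required inequality. By Lemma \ref{lem:start}, we may therefore work inside an induced subgraph $H_*$ with $|H_*|\ge n/2$ and $0<\Delta(H_*)\le K\,d(H_*)$, where $K=4\lceil\log_2n\rceil$.

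Let $M$ be the adjacency matrix of $H_*$. The constant weight $a=1/\Delta(H_*)$ has $Ma\le1$. Hence
\[
 \sigma(a)=1-\frac{d(H_*)}{\Delta(H_*)}\le1-\frac1K\qquad\text{and}\qquad N(a)\ge\frac n2 .
\]
Put $\theta=\eps/8$. Theorem \ref{thm:reweight} gives a weight $b$ with $\sigma(b)\le\theta^2$ and $N(b)\ge\frac n2(\theta^2/K)^{C_0}$.

We next remove the vertices of large weighted degree. Let $g=Mb$ and $S=\{g>1+\theta\}$. On $S$ we have $g\le(1+1/\theta)(g-1)$, and $\E_b(g-1)_+\le\theta^2/2$. It follows that $\E_b\one_S\le\E_b[g\one_S]\le\theta$. Also $\E_bg\ge1-\theta$. By the symmetry of $M$, the weight $b'=b\one_{S^c}$ satisfies
\[
 \sum_xb'(x)(Mb')(x)\ge|b|\bigl(\E_bg-2\E_b[g\one_S]\bigr)\ge(1-3\theta)|b'| .
\]
Writing $N=N(b')$, we have shown that
\begin{equation}\label{eq:bprime}
 Mb'\le1+\theta\ \text{ on }\supp b',\qquad\E_{b'}[Mb']\ge1-3\theta,\qquad N\ge\frac n4\Bigl(\frac{\theta^2}K\Bigr)^{C_0}.
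\end{equation}
Set $D=1/\max b'$ and $D_0=100\,\theta^{-2}\ln n$.

Suppose that $D<D_0$. Keep each vertex $x$ independently with probability $Db'(x)/(2D_0)$. The expected number of vertices kept is $N/(2D_0)$. By \eqref{eq:bprime}, the expected number of edges among them is at most
\[
 \frac12\cdot\frac N{2D_0}\cdot\frac{2D}{2D_0}\le\frac N{4D_0}.
\]
Deleting one endpoint of each edge shows that there is an independent set of size at least $N/(4D_0)$.

Suppose that $D\ge D_0$, and sample $U$ as in Lemma \ref{lem:sample}, using the weight $b'$. The entries of $M$ are at most $1$, so $|b'|\ge\max Mb'\ge1/2$. Hence $N=D|b'|\ge D_0/2$. The variable $|U|$ has mean $N$ and variance at most $N$. The variable $W=\sum_{x\in U}(Mb')(x)$ has mean at least $(1-3\theta)N$ and variance at most $4N$. By Chebyshev's inequality, the bounds
\[
 \bigl||U|-N\bigr|\le\theta N\qquad\text{and}\qquad W\ge(1-4\theta)N
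\]
both hold except with probability at most $5/(\theta^2N)\le1/10$. The estimate \eqref{eq:conc} fails with probability at most $2n^{-9}$.

Fix a set $U$ for which all three estimates hold, and let $H$ be the subgraph induced by $U$. Then $|H|\ge N/2$ and $\Delta(H)\le(1+2\theta)D$, while
\[
 d(H)\ge D\Bigl(\frac W{|U|}-\theta\Bigr)\ge D\Bigl(\frac{1-4\theta}{1+\theta}-\theta\Bigr)\ge(1-6\theta)D .
\]
Therefore $d(H)\ge(1-8\theta)\Delta(H)=(1-\eps)\Delta(H)$.

In both cases we have found a suitable subgraph on at least $N/(4D_0)$ vertices. Each of $\theta$, $1/K$ and $1/D_0$ is at least a fixed power of $\eps/\ln n$, so \eqref{eq:bprime} proves the claim.

\emph{Claim (ii):} Let $H$ be given by (i) with $\eps'=\eps/6$ in place of $\eps$, and put $\Delta=\Delta(H)$. We may assume that $\Delta>0$. Delete vertices one at a time for as long as some vertex has current degree less than $(1/2-\eps')\Delta$. Each deletion lowers the sum of the degrees by less than $(1-2\eps')\Delta$. If $m|H|$ vertices remain, then
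\[
 m\Delta\ge(1-\eps')\Delta-(1-m)(1-2\eps')\Delta ,
\]
which gives $m\ge1/2$. All degrees in the remaining graph lie between $(1/2-\eps')\Delta$ and $\Delta$. Since $2/(1-2\eps')\le2+\eps$, the claim follows after increasing $C$.
\end{proof}

\subsection{Proofs for additive error}\label{subsec:additive}

\begin{proof}[Proof of Theorem \ref{thm:additive}]
We treat both claims together. Let $C_1=17C_0+23$ and $C\ge2C_1$. If $\eps^Cn\le1$, single vertices suffice. We therefore assume that $\eps^Cn>1$, which implies $n>2^C$ and $\eps^{C_1}n\ge\sqrt n$.

Let $A$ be the adjacency matrix of the graph. For (i), put $M(x,y)=1+A(x,y)$ for all $x,y$, including $x=y$. For (ii), use the same formula when $x$ and $y$ lie in different parts, and put $M(x,y)=0$ otherwise. In both cases, the constant weight $a=1/(2n)$ has $1/2\le Ma\le1$. Thus $\sigma(a)\le1/2$ and $N(a)\ge n$.

Put $\theta=\eps/80$, so that $\theta\ge\eps^8$. Theorem \ref{thm:reweight} gives a weight $b$ with
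\[
 \E_b|Mb-1|\le\theta^2\qquad\text{and}\qquad N(b)\ge(\theta^2/2)^{C_0}n\ge\eps^{17C_0}n .
\]

We claim that $Mb\ge|b|/3$ everywhere. In case (i), even $Mb\ge|b|$ holds. In case (ii), the symmetry of $M$ gives $\sum_Xb\,Mb=\sum_Yb\,Mb$. Hence the total weights of $X$ and $Y$ differ by at most $\theta^2|b|$. Each of them is therefore at least $|b|/3$, which proves the claim. Since $\E_b[Mb]\le1+\theta^2$, it follows that $|b|\le4$.

Obtain $b'$ from $b$ by setting the weight to zero wherever $|Mb-1|>\theta$. By Markov's inequality, this removes total weight at most $\theta|b|\le4\theta$. Every weighted degree thus changes by at most $8\theta$, and we get
\[
 |Mb'-1|\le9\theta\ \text{ on }\supp b',\qquad N(b')\ge N(b)/2 .
\]
For $D=1/\max b'=N(b')/|b'|$, we have $D\ge N(b)/8\ge\eps^{17C_0+3}n$. Consequently,
\[
 D/4\ge\theta^2D/10\ge\eps^{C_1}n\ge\sqrt n .
\]
Since $4ne^{-\sqrt n}<1$, Lemma \ref{lem:sample} gives a set $U\subseteq\supp b'$ such that
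\begin{equation}\label{eq:final}
 \bigl|(M\one_U)(x)-D\bigr|\le10\theta D\qquad\text{for all }x\in\supp b'.
\end{equation}

\emph{Claim (i):} Here $(M\one_U)(x)=\deg(x,U)+|U|\le2|U|$. Applying \eqref{eq:final} at any vertex of $\supp b'$ gives $|U|\ge D/4\ge\eps^Cn$. It also shows that the degrees in the subgraph induced by $U$ differ by at most $20\theta D\le\eps|U|$.

\emph{Claim (ii):} Every vertex of $\supp b'$ has positive weighted degree, so $\supp b'$ meets both parts. Put $X'=U\cap X$ and $Y'=U\cap Y$. For $x\in X$ we have $(M\one_U)(x)=\deg(x,Y')+|Y'|\le2|Y'|$. As before, \eqref{eq:final} gives $|Y'|\ge D/4\ge\eps^Cn$, and the degrees from $X'$ into $Y'$ differ by at most $20\theta D\le\eps|Y'|$. The same argument applies with the two parts exchanged.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $\gamma=1/(6C)$, and let $n$ be large. Theorem \ref{thm:additive}(i), with $\eps=n^{-3\gamma}$, gives an induced subgraph $H$ on $k\ge\sqrt n$ vertices with $\Delta(H)-\delta(H)\le n^{-3\gamma}k$.

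If $\Delta(H)<n^{-\gamma}k/2$, then $H$ has an independent set of size at least $k/(\Delta(H)+1)\ge n^\gamma$. Otherwise $\delta(H)\ge(1-2n^{-2\gamma})\Delta(H)$, and $H$ itself is $(1+n^{-\gamma})$-nearly regular.
\end{proof}

\section{The procedure and an example}\label{sec:algorithm}

The proofs are constructive. Each application of Lemma \ref{lem:descent} is either the explicit operation of Lemma \ref{lem:scale}, or an update read off from the dual pair of linear programs \eqref{eq:primal} and \eqref{eq:dual}. These programs have $O(n)$ variables and constraints. Theorem \ref{thm:main} requires $O(\log\log n+\log(1/\eps))$ such steps, followed by random sampling and deletion.

The second-order step cannot be left out, because the first-order gain $\Gamma$ can vanish at a weight that is far from regular.

\begin{example}
Let $V=\{1,2\}$ and
\[
 M=\begin{pmatrix}3/8&1/4\\1/4&1/6\end{pmatrix},\qquad a=(1,3).
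\]
Then $Ma=(9/8,3/4)$, so $F(t)=1/4$ at both vertices and $\sigma(a)=1/4$. For $z=(2,-1)$, we have $zt=F(t)$ and $Tz=0$. Hence $\Gamma=0$ by \eqref{eq:dual}. The second-order step with $s=1/4$ gives $b=(23/16,33/16)$ and $Mb=(135/128,45/64)$. Thus $\sigma(b)=197/896<1/4$. The vertex that gains weight moves closer to degree $1$, while the vertex that moves further from degree $1$ loses weight.
\end{example}

\section{Conclusions}\label{sec:conclusions}

We have shown that the weighted degrees of a symmetric nonnegative matrix can be equalized on average at polynomial cost. This determines $f(n,c)$ up to a power of $\log n$ for every fixed $c>2$. It also gives a polynomial lower bound, with an absolute exponent, when $c-1$ is polynomially small, and it gives degree-regular pairs of polynomial relative size.

Several questions remain. The restriction $c>2$ enters only in the last deletion argument of Section \ref{subsec:relative}. By Theorem \ref{thm:main}(i), the obstacle for $1<c\le2$ is a small fraction of vertices of low degree, whose removal may force further removals. We do not know whether $f(n,c)=n^{1-o(1)}$ in this range. For $c>2$, it would be interesting to find the correct power of the logarithm, and in particular to decide whether the upper bound in \eqref{eq:aks1} is tight. Finally, our sampling step introduces fluctuations in the degrees, so a further idea would be needed to obtain exactly regular induced subgraphs in this way.

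\end{document}
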